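\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dA}{\mathbb A}
\newcommand{\dC}{\mathbb C}
\newcommand{\dQ}{\mathbb Q}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sS}{\mathscr S}
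\newcommand{\rH}{\mathrm H}
\newcommand{\rU}{\mathrm U}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\tc}{\mathtt c}
\newcommand{\CF}{\mathbf 1}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\title[Cycles on CM abelian varieties]{Algebraic cycles on CM abelian varieties and tame derivatives of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this article, we prove that the homologically trivial cycles on a CM abelian variety over $\Qb$ have infinite-dimensional Abel--Jacobi image in every nonzero piece of the cohomology of odd degree at least three, as the Beilinson--Bloch conjecture predicts. The CM field and the Hodge level are arbitrary. The main tool is a criterion, in terms of Mazur--Tate derivatives, for special cycles on unitary Shimura varieties to have nonzero Abel--Jacobi image. It allows arbitrary ramification.
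\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In 1969, Griffiths \cite{Gri} used the Abel--Jacobi map to find homologically trivial cycles that are not algebraically trivial. In the 1980s, Bloch \cite{Blo} and Beilinson \cite{Bei} conjectured that over a number field the rank of the group of homologically trivial cycles is the order of vanishing of an $L$-function at its center. The conjecture applies separately to each piece of the cohomology.

For an abelian variety with complex multiplication, these are $L$-functions of Hecke characters, and infinitely many of their finite order twists have root number $-1$. Over $\Qb$, every simple piece of the odd cohomology should therefore carry infinitely many independent cycles. In degree one this is a theorem of Frey and Jarden \cite{FJ}. In higher degree, the evidence is of two kinds.
\begin{itemize}
\item Cycles built from curves. Harris \cite{Har} and Bloch \cite{Blo} treated the Ceresa cycle of the Fermat quartic, and Buhler, Schoen and Top \cite{BST} treated triple products of elliptic curves. Recently Shnidman and Sweeting \cite{SS} obtained Griffiths groups of infinite rank over $\Qb$ for certain triple products. Such cycles only reach pieces of Hodge level at most three.
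\item Heegner cycles on Kuga--Sato varieties, studied by Schoen \cite{Sch} and by Bertolini, Darmon and Prasanna \cite{BDP17}. They reach higher levels. However, moving them to a power of a CM elliptic curve requires cases of the Tate conjecture \cite{BDP14}.
\end{itemize}

Compact ball quotients give another way to reach CM abelian varieties. Their Albanese varieties are of CM type \cite{Liu}, and theta series of higher rank give products of one-forms, see \cite{BMM}. Such products are central to the recent proof of the Hodge conjecture for CM abelian varieties \cite{OAI}. On the ball quotients themselves, Li and Liu \cite{LL,LL2} proved that special cycles are nonzero in the Chow group when a central derivative is nonzero. Disegni and Liu \cite{DL} proved a $p$-adic version, which detects the Abel--Jacobi image. These theorems prescribe the local representations at all nonsplit places, which is very restrictive for sums of Hecke characters. We replace the $p$-adic derivative by a tame one. This removes the restriction and allows us to prove the prediction for all CM abelian varieties.

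\subsection{Main results}
For a smooth projective variety $Y$ over $\Qb\subset\dC$, let $\CH_i(Y)^0$ be the Chow group of homologically trivial cycles of dimension $i$. The \emph{level} of a Hodge structure is the largest $|a-b|$ among its Hodge types $(a,b)$.

Let $A$ be a CM abelian variety over $\Qb$, and let $E_0\subset\Qb$ be a Galois CM field into which the CM fields of its simple factors embed. For a sub-Hodge structure $M\subset\rH^{2r-1}(A(\dC),\dQ)$, the space $M_p=M\otimes\dQ_p$ is stable under an open subgroup of the Galois group. Thus the $p$-adic Abel--Jacobi map induces
\[
\AJ_M\colon\CH_{r-1}(A)^0\longrightarrow\varinjlim_K\rH^1(K,M_p^\vee(1-r)),
\]
where $K$ runs over sufficiently large number fields.

\begin{theorem}\label{thm:main}
Let $r\geq2$, and let $M\subset\rH^{2r-1}(A(\dC),\dQ)$ be a nonzero sub-Hodge structure. For every odd prime $p$ that splits completely in $E_0$, the image of $\AJ_M$ spans a $\dQ_p$-vector space of infinite dimension.
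\end{theorem}

Let $N_j\subset\CH_i(Y)^0$ be generated by the images, under correspondences, of homologically trivial cycles of dimension less than $j$ on smooth projective varieties. This is Nori's filtration \cite{Nor} up to indexing. The quotient by $N_1$ is the Griffiths group.

\begin{corollary}\label{co:griffiths}
Suppose that the Chow motive of $Y$ is a direct summand of a finite sum of Tate twists of motives of CM abelian varieties. If $\rH^{2i+1}(Y(\dC),\dQ)$ has level $2j+1\geq3$, then $\CH_i(Y)^0/N_j$ has infinite rank. In particular, so does the Griffiths group of $i$-cycles on $Y$.
\end{corollary}

This applies to a CM abelian variety of dimension $g$ for all $1\leq i\leq g-2$, with $j=\min(i,g-1-i)$. By \cite{SK}, it also applies to products of Fermat hypersurfaces.

We now state the criterion on which the proof rests. Fix an odd prime $p$ and an isomorphism $\dC\simeq\Qb_p$, and let $\cO\subset\Qb_p$ be the ring of integers. Let $E/F$ be a CM extension with $F\neq\dQ$. Put $n=2r$, and let $G=\rU(r,r)$ be the quasi-split unitary group over $F$.

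\begin{assumption}\label{asp:main}
Let $\pi$ be a cuspidal automorphic representation of $G(\dA_F)$ with base change $\Pi$. Let $Q$ be a finite, possibly empty, set of odd primes that are different from $p$ and unramified in $E$. We suppose:
\begin{enumerate}
\item at archimedean places, $\pi_v$ is the holomorphic discrete series with the infinitesimal character of the trivial representation;
\item at finite places, $\pi_v$ is tempered;
\item $\varepsilon(\frac12,\Pi)=-1$;
\item every place $v$ of $F$ above $Q$ splits in $E$, and $\pi_v$ is the twist of an unramified representation by a character.
\end{enumerate}
\end{assumption}

Theta dichotomy attaches to $\pi$ a hermitian space $V$ over $E$ of dimension $n$, of signature $(n-1,1)$ at one real place and positive definite at the others. At finite places, $V_v$ is the space to which $\pi_v$ has a nonzero theta lift $\tilde\pi_v$; see \cite[Section 3]{LL}. Put $\tilde\pi=\otimes_{v\nmid\infty}\tilde\pi_v$. Let $X_L$ be the Shimura varieties of $\rU(V)$, which are projective of dimension $2r-1$ over $E$. Let $\mathbf V_{\pi,L}$ be the sum of the $\tilde\pi^L$-isotypic and $(\tilde\pi^\vee)^L$-isotypic parts of $\rH^{2r-1}(X_{L,\Qb},\Qb_p(r))$. For a homologically trivial $\Qb_p$-combination $Z$ of special cycles of codimension $r$, write
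\[
\AJ_\pi(Z)\in\rH^1(E,\mathbf V_{\pi,L})
\]
for the projection of its Abel--Jacobi image.

\begin{definition}\label{def:admissible}
Let $\Sigma$ be a finite set of primes. A pair $(k,\ell)$, with $k\geq1$ and $\ell\notin\Sigma\cup Q$ a prime, is \emph{$\Sigma$-admissible} if $\ell$ splits completely in $E(\mu_{p^k})$ and every prime in $\Sigma$ is a $p^k$-th power modulo $\ell$.

For such a pair, put $\Delta=\dZ/p^k$ and choose a surjection $\log\colon\dQ^\times\backslash\dA_\dQ^\times\to\Delta$ of conductor $\ell$. A character $\xi$ of $\Delta$ gives a Hecke character $\xi_K=\xi\circ\log\circ\mathrm N_{K/\dQ}$ of every number field $K$. We identify $\dC[\Delta]$ with the ring of functions of $\xi$, and define
\[
\Theta_\ell(\pi)\in\dC[\Delta],\qquad\Theta_\ell(\pi)(\xi)=L^{(\ell)}(\tfrac12,\Pi\otimes\xi_E),
\]
where the factors above $\ell$ and $\infty$ are omitted. The \emph{tame derivative} is
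\[
\partial\colon\cO[\Delta]\to\cO/p^k,\qquad\sum_d a_d[d]\mapsto\sum_d d\,a_d .
\]
\end{definition}

\begin{theorem}\label{thm:tame}
Let $(\pi,Q)$ be as in Assumption \ref{asp:main}. Suppose that $\AJ_\pi$ vanishes at every level. Then there are a finite set of primes $\Sigma$, disjoint from $Q$, and a constant $c\in\dC^\times$ such that
\[
c\,\Theta_\ell(\pi)\in\cO[\Delta]\quad\text{and}\quad\partial(c\,\Theta_\ell(\pi))=0
\]
for every $\Sigma$-admissible pair $(k,\ell)$.
\end{theorem}

\begin{remark}
We make three comments on the hypotheses.
\begin{enumerate}
\item For $Q=\emptyset$, Theorem \ref{thm:tame} puts no condition on the ramification of $\pi$ or of $E/F$. It needs no ordinarity at $p$ and no description of the Galois representation $\mathbf V_{\pi,L}$. On the other hand, it is only an implication, whereas \cite{LL,DL} prove height formulae.
\item The splitting of $p$ in Theorem \ref{thm:main} is imposed so that Katz's measure is available.
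\item As in \cite{LL,DL}, we use the endoscopic classification for unitary groups \cite{Mok,KMSW}. The multiplicity formula is needed only for generic parameters.
\end{enumerate}
\end{remark}

\subsection{Structure of this paper}
Three difficulties have to be resolved. Local heights of special cycles are hard to compute at bad places. The cycles lie on $X_L$ and not on $A$. Finally, some derivative must be shown to be nonzero. We deal with them in this order.

\medskip
\noindent\textbf{(I) The tame criterion (Sections \ref{sec:doubling} and \ref{sec:indices}).}
\begin{itemize}
\item Two cycles with trivial absolute classes define an element of $\rH^1(E,\dZ_p(1))$, to which we apply the reciprocity law for $\log$. Admissibility makes $\log$ vanish at the bad places, so no computation is needed there.
\item At good places we compare with an Eisenstein series through the theorem of Li and Zhang \cite{LZ}. This comparison, with its regular test functions and Hecke operators, follows \cite{LL,DL}. Tame derivatives and tame heights are due to Mazur and Tate \cite{MT}.
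\item Above $\ell$ the cycles are norms from a ramified extension. This is the norm relation of \cite{DisE}, and we use it as Perrin-Riou uses norms at $p$ in \cite{PR}.
\end{itemize}

\noindent\textbf{(II) Products of one-forms (Section \ref{sec:forms}).}
\begin{itemize}
\item When $\Pi$ is a suitable sum of characters, we show that $\mathbf V_{\pi,L}$ lies in the span of cup products of one-forms of prescribed CM types. We use the cocycles of \cite{BMM}, in the middle degree.
\end{itemize}

\noindent\textbf{(III) Nonvanishing (Sections \ref{sec:hecke} and \ref{sec:cycles}).}
\begin{itemize}
\item We start with a nonzero central value, and change the root number by twists of $p$-power order at an inert prime $q$. The Euler factor at $q$ forces one twist to have nonzero tame derivative. The averaging over twists is like that of Kriz and Nordentoft \cite{KN}. Varying $q$ gives infinitely many independent cycles.
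\end{itemize}

\section{Notations}\label{sec:notations}

Complex numbers are regarded as $p$-adic numbers through $\dC\simeq\Qb_p$, with valuation $\val$ normalized by $\val(p)=1$. A \emph{constant} never depends on $(k,\ell)$ or on $\xi$. At a finite place $v$, we write $\varpi_v$ for a uniformizer and $q_v$ for the size of the residue field.

\subsection{Notations for Characters}
Let $E/F$ be a CM extension, with conjugation $\tc$ and quadratic character $\eta_{E/F}$. Put $\psi=\psi_\dQ\circ\Tr_{F/\dQ}$, where $\psi_\dQ$ is the standard additive character.
\begin{enumerate}[(C1)]
\item A Hecke character $\lambda$ of $E$ is \emph{conjugate-symplectic} if $\lambda|_{\dA_F^\times}=\eta_{E/F}$. Its \emph{type} is the function $e\colon\Hom(E,\dC)\to2\dZ+1$ such that $\lambda$ is $z\mapsto(\tau z/|\tau z|)^{e(\tau)}$ at the place of $\tau$. Any such function with $e(\bar\tau)=-e(\tau)$ will be called a type. We say that $\lambda$ has \emph{weight one} if $e$ has values $\pm1$.
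\item We write $\rho_\lambda$ for the $p$-adic Galois character that sends a geometric Frobenius at $w$ to $\lambda(\varpi_w)q_w^{1/2}$. Up to a character of finite order, it depends only on the type.
\item\label{no:root} Local root numbers of $\lambda$ are taken with respect to $x\mapsto\psi(\Tr_{E/F}\delta x)$, where $\delta^\tc=-\delta\neq0$. They are signs. The sign at a split place of $F$ is $1$. At an inert place it is $(-1)^{a+d}$, where $a$ and $d$ are the conductor exponents of $\lambda_v$ and of the additive character \cite{FQ}.
\item For a place $v$ of a number field $K$, we write $\log_v$ for the local component of $\log\circ\mathrm N_{K/\dQ}$. For a $\Sigma$-admissible pair, $\log_v=0$ above $\Sigma\cup\{\infty\}$. We have
\begin{equation}\label{eq:leibniz}
\partial(xy)=x(\CF)\,\partial y+y(\CF)\,\partial x\qquad(x,y\in\cO[\Delta]),
\end{equation}
where $\CF$ is the trivial character.
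\end{enumerate}

\subsection{Notations for Unitary Groups}
Let $\pi$, $Q$ and $V$ be as in the introduction, and put $H=\rU(V)$.
\begin{enumerate}[(U1)]
\item The Weil representation $\omega$ of $\rU(j,j)\times H$ acts on $\sS(V_v^j)$, with trivial splitting character. We embed $G\times G$ in $G^\square=\rU(n,n)$ so that $\sS(V_v^n)=\sS(V_v^r)\otimes\sS(V_v^r)$.
\item We write $T(x)$ for the moment matrix of $x\in V_v^j$. A function on $V_v^n$ is \emph{regular} if $\det T(x)\neq0$ on its support.
\item For a totally positive hermitian matrix $T$ of size $n$, let $\Diff(T)$ be the set of finite places at which $V_v$ does not represent $T$. It consists of an odd number of nonsplit places.
\item For $T_1$ totally positive of size $r$ and $\phi\in\sS(V^r\otimes\dA_F^\infty)^L$, we have Kudla's special cycle
\[
Z_{T_1}(\phi)=\sum_{x\in L\backslash V^r\otimes\dA_F^\infty,\ T(x)=T_1}\phi(x)Z(x)_L
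\]
of codimension $r$ on $X_L$ \cite[Section 4]{LL}. It commutes with pullback to smaller level and with the action of $H(\dA_F^\infty)$.
\item Let $Q'$ be the set of places above $Q$ at which $\pi_v$ is ramified.
\end{enumerate}

\section{Doubling Zeta Integrals with Tame Twists}\label{sec:doubling}

In this section we construct Eisenstein series that represent $\Theta_\ell(\pi)$ and whose level on $G\times G$ is independent of $\ell$.

\subsection{Review of the Doubling Method}
Let $\mathrm I(s,\xi)$ be the normalized induction of $(\xi_E|\cdot|_E^s)\circ\det$ from the Siegel parabolic subgroup of $G^\square$. Put $b_v(s,\xi)=\prod_{i=1}^nL(2s+i,(\xi_F^2\eta_{E/F}^{n-i})_v)$. At a finite place, we normalize the Siegel--Weil section of $\Phi\in\sS(V_v^n)$ as
\[
f_\Phi(g)=b_v(0,\CF)\cdot\omega(g)\Phi(0)\in\mathrm I_v(0,\CF).
\]
For nonsingular $T$, let
\[
W_T(f)=\int f\left(\begin{pmatrix}0&1_n\\-1_n&0\end{pmatrix}\begin{pmatrix}1_n&\beta\\0&1_n\end{pmatrix}\right)\psi(-\tr T\beta)\rd\beta
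\]
be the Whittaker integral. We use the following facts; see \cite{Shi,HKS,Yam} and \cite[Section 3]{LL}.
\begin{enumerate}[(D1)]
\item\label{d:orbital} If $V_v$ does not represent $T$, then $W_T(f_\Phi)=0$. If $T=T(x)$, then $W_T(f_\Phi)$ is $\int_{H(F_v)}\Phi(h^{-1}x)\rd h$ times a number independent of $T$ and $\Phi$.
\item\label{d:siegel} Suppose that all data at $v$ are unramified. Let $f_v^0\in\mathrm I_v(s,\xi)$ be the spherical section with $f_v^0(1)=b_v(s,\xi)$. At $s=0$,
\[
W_T(f_v^0)=P_{T,v}(\xi_F(\varpi_v)^2),
\]
where $P_{T,v}\in\dZ[1/q_v][X]$ is the normalized Siegel series. It equals $1$ for unimodular $T$.
\item\label{d:doubling} Let $\hat\pi$ be the conjugate of $\pi^\vee$ by $J=\mathrm{diag}(1_r,-1_r)$. The Petersson product of $\varphi_1\otimes\varphi_2\in\pi\boxtimes\hat\pi$ with the Eisenstein series of $\otimes f_v$ is the product of the local integrals
\[
Z_v(f_v)=\int_{G(F_v)}f_v(\mathtt w(g,1))\,m_v(g)\rd g .
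\]
Here $m_v$ is the matrix coefficient of $\pi_v^\vee$ determined by $\varphi_1,\varphi_2$, and $\mathtt w$ is an integral matrix of determinant $\pm1$ carrying the standard Lagrangian to the graph of $J$. For unramified data, $Z_v(f_v^0)=L(s+\frac12,\Pi_v\otimes\xi_{E,v})$.
\item\label{d:nonzero} At $s=0$, the integral $Z_v(f_{\phi_1\otimes\phi_2})$ converges and is not identically zero. It depends only on the images of $\phi_1,\phi_2$ in the irreducible representations $\tilde\pi_v,\tilde\pi_v^\vee$ \cite[Section 3]{DisT}. At a split place it can be made nonzero with $\phi_1\otimes\phi_2$ regular \cite[Proposition 3.13]{LL}. At a real place, $Z_v$ is nonzero for lowest weight vectors and the Siegel--Weil section of the Gaussian of the positive definite space.
\end{enumerate}

\subsection{Sections at Split Places}
Let $v\nmid p$ be a split place that is unramified over $\dQ$. Identify $G(F_v)$ and $H(F_v)$ with $\GL_n(F_v)$, and put $K_v=\GL_n(O_{F_v})$, of volume one. An element of $V_v^j$ is a pair $(a,b)\in\Mat_{n,j}\times\Mat_{j,n}$, with moment matrix $ba$. The partial Fourier transform
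\[
\phi^\natural(a,y)=\int\phi(a,b)\psi(\tr by)\rd b
\]
identifies $\sS(V_v^j)$ with $\sS(\Mat_{n,2j}(F_v))$. In this model,
\[
\omega(g,h)\phi^\natural(Y)=|\det g|^{n/2}|\det h|^{-j}\phi^\natural(h^{-1}Yg).
\]
Since $v\nmid p$, the transform and its inverse preserve $\cO$-valued functions.

Suppose that $\pi_v$ is the twist of an unramified representation by $\nu\circ\det$. Take for $\varphi_{1,v},\varphi_{2,v}$ the twists of spherical vectors, scaled so that $m_v=\nu^{-1}\circ\det$ on $K_v$. Define $\phi_1,\phi_2\in\sS(V_v^r)$ by
\begin{equation}\label{eq:test}
\phi_1^\natural=(\nu\circ\det)\CF_{K_v},\qquad\phi_2^\natural=(\nu^{-1}\circ\det)\CF_{K_v}.
\end{equation}

\begin{lemma}\label{lem:section}
There are sections $f_{v,\xi}\in\mathrm I_v(0,\xi)$, one for each character $\xi$ of $\Delta$, such that:
\begin{enumerate}
\item $f_{v,\CF}=f_{\phi_1\otimes\phi_2}$;
\item $K_v\times K_v$ acts on $f_{v,\xi}$ by $(\nu\circ\det)\boxtimes(\nu^{-1}\circ\det)$;
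\item for nonsingular $T$, the function $\xi\mapsto W_T(f_{v,\xi})$ belongs to $\cO[\Delta]$;
\item $Z_v(f_{v,\xi})=\nu(-1)^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\xi$ also for $\xi_{F,v}$, which may be ramified. It has odd order, so $\xi(-1)=1$. Let $\Phi_\xi^\natural$ be the tensor product of the two functions $(\xi^{-1}\circ\det)\phi_i^\natural$. Define the Godement section
\[
f_{v,\xi}(g)=\xi(\det g)\int_{\GL_n(F_v)}\omega(g)\Phi_\xi^\natural(0,y)\,\xi(\det y)^2|\det y|^n\rd^\times y .
\]
It transforms under $\mathrm{diag}(a,d)$ by $\xi(\det ad^{-1})|\det ad^{-1}|^{n/2}$, so it lies in $\mathrm I_v(0,\xi)$.

Part (1) follows from Fourier inversion and the relation $|\det y|^n\rd^\times y=b_v(0,\CF)\rd y$. Part (2) holds because $\xi(\det g)$ cancels the twist in $\Phi_\xi^\natural$.

For (3), Fourier inversion in $\beta$ gives
\[
W_T(f_{v,\xi})=\int_{\GL_n(F_v)}\Phi_\xi(y,Ty^{-1})\,\xi(\det y)^2\rd^\times y .
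\]
The subgroup $K_v\subset H(F_v)$ acts on $\Phi_\xi$ by $\xi^2\circ\det$, so the integrand is left $K_v$-invariant. The integral is therefore a finite sum of values of the integrand, over cosets that can be chosen independently of $\xi$. As a function of $\xi$, each value lies in $\cO[\Delta]$.

For (4), the definition of $\mathtt w$ gives
\[
f_{v,\xi}(\mathtt w(g,1))=|\det g|^{n/2}\int\phi_1^\natural(yg)\phi_2^\natural(yJ)|\det y|^n\rd^\times y=\nu(-1)^r\nu(\det g)\CF_{K_v}(g),
\]
since all factors involving $\xi$ cancel.
\end{proof}

\subsection{The Eisenstein Series}

\begin{definition}\label{def:datum}
A \emph{test datum} consists of a finite set of primes $\Sigma$, a level $L=\prod L_v$, and two $L$-invariant functions $\phi_i=\phi_{i,\Sigma}\otimes\bigotimes_{v\nmid\Sigma}\phi_{i,v}$ on $V^r\otimes\dA_F^\infty$, with the following properties.
\begin{enumerate}
\item The set $\Sigma$ is disjoint from $Q$. It contains $2$, $p$ and the primes ramified in $E$.
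\item If $v\nmid\Sigma$ and $v\notin Q'$, then $\pi_v$ is $G(O_{F_v})$-spherical, $L_v$ is the stabilizer of a self-dual lattice $\Lambda_v$, and $\phi_{i,v}=\CF_{\Lambda_v^r}$.
\item If $v\in Q'$, then $\phi_{i,v}$ is given by \eqref{eq:test}, and $L_v$ is the kernel of $\nu\circ\det$ on $K_v$.
\item At some split place $v_0$ above $\Sigma$, each $\phi_i$ has a tensor factor $\phi_{i,v_0}$, and $\phi_{1,v_0}\otimes\phi_{2,v_0}$ is regular.
\item The group $L^\circ=L\prod_{v\in Q'}K_v$ is neat, and $\det L^\circ\cap E^\times=\{1\}$.
\end{enumerate}
For a $\Sigma$-admissible pair $(k,\ell)$, we obtain $\phi_i^{(\ell)}$ from $\phi_i$ by using \eqref{eq:test}, with $\nu=1$, at all places above $\ell$. It is still $L$-invariant.
\end{definition}

Fix a test datum and an admissible pair. We form a section of $\mathrm I(0,\xi)$ by taking the Gaussian section at real places, $f_{\phi_{1,\Sigma}\otimes\phi_{2,\Sigma}}$ above $\Sigma$, the sections $f_{v,\xi}$ at $Q'$ and above $\ell$, and $f_v^0$ elsewhere. This makes sense because $\xi_F$ is trivial above $\Sigma\cup\{\infty\}$. The infinite product of the $b_v(s,\xi)$ is defined by analytic continuation. It is holomorphic at $s=0$, since $\xi_F^2\eta_{E/F}\neq1$. Let $\cE_\xi$ be the restriction to $G\times G$ of the Eisenstein series at $s=0$, a point of the unitary axis.

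Let $w_v(T)$ be the Whittaker integral at $v$ for $\xi=\CF$, with the places above $\Sigma$ treated as a single place. For $T_1,T_2$ totally positive of size $r$ and an inert place $v\nmid\Sigma$, put
\[
I_v(T_1,T_2)=\sum_{\substack{T=\left(\begin{smallmatrix}T_1&*\\ *&T_2\end{smallmatrix}\right)>0\\ \Diff(T)=\{v\}}}P_{T,v}'(1)\prod_{v'\neq v,\ v'\nmid\infty}w_{v'}(T).
\]

\begin{proposition}\label{prop:eisenstein}
The forms $\cE_\xi$ have the following properties.
\begin{enumerate}
\item They are holomorphic, of a weight and level independent of $(k,\ell,\xi)$.
\item Suppose that $\varphi_1,\varphi_2$ have lowest weight, and are spherical or twisted spherical away from $\Sigma$. The Petersson product of $\cE_\xi$ with $\varphi_1\otimes\varphi_2$ is a nonzero constant times $Z_\Sigma(f_{\phi_{1,\Sigma}\otimes\phi_{2,\Sigma}})\cdot\Theta_\ell(\pi)(\xi)$.
\item Let $a(\xi)$ be the Fourier coefficient of $\cE_\xi$ of index $(T_1,T_2)$ at the identity of $(G\times G)(\dA_F^\infty)$, divided by the archimedean Whittaker constant. It vanishes unless $T_1,T_2>0$. For every constant $c\neq0$ of sufficiently large valuation, we have $ca\in\cO[\Delta]$, $cI_v(T_1,T_2)\in\cO$, and
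\[
\partial(ca)=2\sum_{v\nmid\Sigma\ \mathrm{inert}}\log_v(\varpi_v)\cdot cI_v(T_1,T_2).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the $T$-th Fourier coefficient on $G^\square$ at a point $g$ with $g_{v_0}=1$. As a function of the Schwartz function at $v_0$, it is a distribution supported on $\{x:T(x)=T\}$. By regularity it vanishes for singular $T$. For nonsingular $T$ it is the product of the local Whittaker functions. The archimedean factor vanishes unless $T>0$, and is then the usual holomorphic exponential times a constant independent of $T$. By weak approximation, the Eisenstein series is holomorphic. The assertion on the level follows from Lemma \ref{lem:section}(2). This proves (1).

Part (2) follows from \ref{d:doubling}, \ref{d:nonzero} and Lemma \ref{lem:section}(4). Indeed, the Euler factors of $\Pi\otimes\xi_E$ are $1$ at $Q'$, and are nonzero constants above $\Sigma$.

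For (3), $a$ is a finite sum, over $T>0$ with diagonal blocks $T_1,T_2$, of products of finite Whittaker integrals. The factor above $\Sigma$ is independent of $\xi$. By \ref{d:orbital} and $L$-invariance, it lies in a fixed finitely generated subgroup of $\dC$. So it becomes integral after multiplication by $c$. All other factors lie in $\cO[\Delta]$, by \ref{d:siegel} and Lemma \ref{lem:section}(3).

If $\Diff(T)$ contains a place above $\Sigma$, the product is zero. Otherwise $\Diff(T)$ consists of inert places $v\nmid\Sigma$, and $P_{T,v}(1)=0$ at each of them. By \eqref{eq:leibniz}, only those $T$ with $\Diff(T)=\{v\}$ contribute to the derivative. For these, we use $\partial P_{T,v}([2\log_v\varpi_v])=2\log_v(\varpi_v)P'_{T,v}(1)$.
\end{proof}

\section{A Reciprocity Law for Special Cycles}\label{sec:indices}

Fix a test datum and write $X=X_L$. For an admissible pair and $T_1,T_2>0$, put $Z_i=Z_{T_i}(\phi_i^{(\ell)})$. We write $\rH^*(-,\cO(j))$ for continuous \'etale cohomology with coefficients in $\dZ_p(j)$, tensored with $\cO$. The \emph{absolute class} of a cycle is its class in $\rH^{2r}(X,\cO(r))$.

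\subsection{Integral Models and Local Indices}
After adding to $\Sigma$ finitely many primes outside $Q$, we may assume that $X$ has a smooth projective model away from $\Sigma\cup Q$, which over a finite extension is a union of components of the moduli space of \cite{RSZ}. The variety $X_{L^\circ}$ has such a model over a finite extension of $E_w$ also for $w$ above $Q$. The map $X\to X_{L^\circ}$ is an isomorphism on each geometric component, by Definition \ref{def:datum}(3) and (5). So $X$ has potentially good reduction above $Q$.

\begin{lemma}\label{lem:disjoint}
Let $Z(x_1),Z(x_2)$ be special cycles with $x_{i,v_0}$ in the support of $\phi_{i,v_0}$. Then they are disjoint. So are their closures in the above model at every place $w\nmid\Sigma$ that is split over $F$.
\end{lemma}
\begin{proof}
This is the argument of \cite[Section 7]{LL}. A common geometric point gives a pair of abelian varieties $(A_0,A_1)$ with $O_E$-actions, of signatures $\Psi$ and $n\Psi-\tau_0+\bar\tau_0$, where $\Psi$ is a CM type. It also gives $n$ quasi-homomorphisms $A_0\to A_1$, whose moment matrix is nonsingular by regularity. Hence $A_1$ is $O_E$-linearly isogenous to $A_0^n$. In characteristic zero this contradicts the signatures. At a split place $w$, the $w$-divisible groups of $A_1$ and $A_0^n$ have dimensions differing by one, which is again a contradiction.
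\end{proof}

Suppose that $\phi_{1,\Sigma},\phi_{2,\Sigma}$ are $\cO$-valued and that $Z_1,Z_2$ have zero absolute class. Choose $\gamma\in\rH^{2r-1}(X\setminus|Z_2|,\cO(r))$ whose boundary is the class of $Z_2$ with supports. Writing $Z_1=\sum a_YY$, we put
\[
u=\sum a_Y\Tr_Y(\gamma|_Y)\in\rH^1(E,\cO(1)).
\]
Changing $\gamma$ by a class on $X$ changes $u$ by the trace of its cup product with the absolute class of $Z_1$. So $u$ is independent of $\gamma$, and the same holds over every completion of $E$.

For $w\nmid p$, the valuation $\ord_w(u)\in\cO$ is Beilinson's local index of $Z_1$ and $Z_2$, up to a universal sign \cite{Bei}. At a place of good reduction, it is the intersection number of any extensions of the cycles to the model \cite[Appendix B]{LL}. The Kudla--Rapoport conjecture computes it at inert places.

\begin{theorem}[Li--Zhang]\label{thm:LZ}
There is a constant $c_L\neq0$, independent of $v$, $T_i$ and the test functions, such that $\ord_v(u)=c_L\,I_v(T_1,T_2)$ for every inert place $v\nmid\Sigma$.
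\end{theorem}

This is the semi-global identity \cite[Theorem 1.3.1]{LZ}, in the form of \cite[Proposition 8.1]{LL}, with $\log q_v^2$ cancelled from both sides. It applies because the prime below $v$ is odd and unramified in $E$, and all data above that prime are unramified. It puts no condition on the data above other primes.

\subsection{The Reciprocity Law}

\begin{proposition}\label{prop:reciprocity}
If $\phi_{1,\Sigma},\phi_{2,\Sigma}$ are $\cO$-valued and $Z_1,Z_2$ have zero absolute class, then
\[
\sum_{v\nmid\Sigma\ \mathrm{inert}}\log_v(\varpi_v)\ord_v(u)=0\quad\text{in }\cO/p^k .
\]
\end{proposition}
\begin{proof}
By Kummer theory, $u$ has an image in $(E^\times/p^k)\otimes\cO$. Hence $\sum_w\log_w(u)=0$, the sum being over all places of $E$. The terms above $\Sigma\cup\{\infty\}$ vanish because $\log_w=0$. An inert place $v\nmid\Sigma$ contributes $2\log_v(\varpi_v)\ord_v(u)$. It remains to prove that $\log_w(u)=0$ when $w\nmid\Sigma$ is split over $F$.

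Let $\cX$ be the smooth projective model at $w$. If $w$ lies above $Q$, we first make a finite extension. The restriction map from $\rH^{2r}(\cX,\cO(r))$ to the generic fiber is injective. Indeed, the residue of the cup product with a uniformizer recovers the restriction to the special fiber, which is an isomorphism by proper base change. Thus the closure $\overline{Z_2}$ has zero class, and we may compute $u$ locally with a class
\[
\gamma_0\in\rH^{2r-1}(\cX\setminus|\overline{Z_2}|,\cO(r)).
\]

Let $Y$ be a normal variety of dimension $r-1$ over a finite extension $E'$ of $E_w$, with a finite map to a cycle $Z(x_1)$ as in Lemma \ref{lem:disjoint}. By that lemma, $\gamma_0|_Y$ extends to the normalization of $\overline{Z(x_1)}$ in $Y$, which is proper and flat over $O_{E'}$. Its trace to $E'$ therefore lies in $\rH^1(O_{E'},\cO(1))$. In other words,
\begin{equation}\label{eq:units}
\text{$Y$ contributes to $u$ a combination of norms of units of $E'$.}
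\end{equation}
In particular $\ord_w(u)=0$. This settles the case $w\nmid\ell$, where $\log_w$ is unramified.

Now let $w\mid v\mid\ell$, and put $K_v^1=\ker(\log_v\circ\det\colon K_v\to\Delta)$. Obtain $L^1$ from $L$ by replacing $K_v$ with $K_v^1$. Obtain $\phi^1$ from $\phi_1^{(\ell)}$ by replacing $\CF_{K_v}$ with $\CF_{K_v^1}$ in \eqref{eq:test}. Then $\phi^1$ is $\cO$-valued, and $\phi_1^{(\ell)}=\sum_{h\in L/L^1}\omega(h)\phi^1$. Hence $Z_1$ is the pushforward of $Z_{T_1}(\phi^1)$ along $X_{L^1}\to X$.

The geometric components of $X_{L^1}$ are indexed by $\rU(1)(F)\backslash\rU(1)(\dA_F^\infty)/\det L^1$. By Shimura reciprocity,  $z\in\dA_E^\times$ acts on them through $(z/z^\tc)^{\pm1}$. By Definition \ref{def:datum}(5), inertia at $w$ thus acts freely through its quotient $\Delta$. So every component of $X_{L^1}\otimes E_w$ is a scheme over a field $E'$ of ramification index $p^k$. Norms of units of such a field are $p^k$-th powers modulo $w$. Applying \eqref{eq:units} to the components of $Z_{T_1}(\phi^1)$ gives $\log_w(u)=0$.
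\end{proof}

\subsection{Proof of the Tame Criterion}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
By \ref{d:nonzero}, we can choose a test datum and cusp forms $\varphi_1,\varphi_2$ with $Z_\Sigma\neq0$. We shall enlarge $\Sigma$ several times, always avoiding $Q$.

\emph{Step 1: trivial absolute classes.}
Let $\sigma$ be an automorphic representation that contributes to $\rH^*(X_{\Qb},\Qb_p)$. Suppose that its finite part agrees with $\tilde\pi$ away from $v_0$ and $Q$. Then its parameter is $\Pi$. Since the omitted places are split, its finite part is $\tilde\pi$. Also $\sigma_\infty$ is tempered, so $\sigma$ contributes only in degree $2r-1$.

Hence there is a Hecke operator $t_1$ of level $L$, supported away from $v_0$ and $Q$, that is the identity on $\tilde\pi^L$ and zero on all other constituents of the cohomology. Choose $t_2$ in the same way for $\tilde\pi^\vee$. Enlarge $\Sigma$ to cover their supports, and replace $\phi_i$ by $t_i^3\phi_i$. By \ref{d:nonzero}, we still have $Z_\Sigma\neq0$.

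Let $Z$ be a combination of special cycles. Then $t_iZ$ is homologically trivial. The Abel--Jacobi image of $t_i^2Z$ is zero, because $\AJ_\pi=0$. So the rational absolute class of $t_i^2Z$ lies in the last step of the Hochschild--Serre filtration, a subquotient of $\rH^2(E,\rH^{2r-2}(X_{\Qb},\Qb_p(r)))$. This group is killed by $t_i$.

Scale $\phi_{i,\Sigma}$ to be $\cO$-valued. The absolute classes of the cycles $Z_i$ are now torsion, for all $\ell$ and $T_i$. Every absolute cycle class comes from the cohomology of a fixed smooth model over a ring $O_E[1/N]$ with $p\mid N$, and this cohomology is finitely generated over $\dZ_p$. So one power of $p$ kills all these torsion classes. Multiply $\phi_{i,\Sigma}$ by that power. Proposition \ref{prop:reciprocity}, Theorem \ref{thm:LZ} and Proposition \ref{prop:eisenstein}(3) then give a constant $c\neq0$ with
\begin{equation}\label{eq:coefficient}
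ca\in\cO[\Delta],\qquad\partial(ca)=0
\end{equation}
for every Fourier coefficient $a$ at the identity.

\emph{Step 2: extracting the $L$-value.}
By Proposition \ref{prop:eisenstein}(1), all $\cE_\xi$ lie in one finite-dimensional space of holomorphic forms. On this space, the Petersson product with $\varphi_1\otimes\varphi_2$ is a finite linear combination of Fourier coefficients at points $(g_1,g_2)\in(G\times G)(\dA_F^\infty)$. By weak approximation, we may take these points trivial at $v_0$, above $Q$, and at almost all places.

Enlarge $\Sigma$ so that they are supported above $\Sigma$. The coefficients at $(g_1,g_2)$ are then the coefficients at the identity for the test functions $\omega(g_i)\phi_i$. These functions are still in the image of $t_i^3$. So \eqref{eq:coefficient} holds for them too, with another constant. The theorem now follows from Proposition \ref{prop:eisenstein}(2).
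\end{proof}

\section{Theta One-Forms and the Middle Cohomology}\label{sec:forms}

From now on $r\geq2$ and $m=n-1$. Write $\rH^i=\varinjlim_L\rH^i(X_L(\dC),\dC)$, and let $v_\infty$ be the real place at which $V$ is indefinite.

\subsection{Theta One-Forms}
Let $W$ be a skew-hermitian space of odd dimension over $E$, and let $\lambda$ be a conjugate-symplectic splitting character for $H$. Fix a real place $v$ and an embedding of $E$ above it. Let $e$ be the value of the type of $\lambda$ there, and let $(a,b)$ be the signature of $W_v$.

We recall the Fock model $\cP_v$ of the Weil representation of $H\times\rU(W)$; see \cite{Pau,BMM}. The maximal compact subgroup of $H(F_v)$ is $\rU(s)\times\rU(n-s)$, where $s=m$ for $v=v_\infty$ and $s=n$ otherwise. It acts on the polynomial ring $\cP_v$ by linear substitutions, twisted by
\begin{equation}\label{eq:fock}
{\det}^{(a-b+e)/2}\boxtimes{\det}^{(b-a+e)/2}.
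\end{equation}
The variables moved by $\rU(s)$ form $a$ copies $(z_{ij})_{1\leq i\leq s}$ of the standard representation and $b$ copies $(z'_{ij})_{1\leq i\leq s}$ of its dual. This also fixes our labelling of signatures.

Now let $\mu$ have weight one. Let $W$ be a line of signature $(1,0)$ where $e=-1$, and of signature $(0,1)$ where $e=1$. By \eqref{eq:fock}, the polynomial $1$ is $H(F_v)$-invariant at the definite places. At $v_\infty$, the variables $z_{i1}$, respectively $z'_{i1}$, span a copy of $\fp^+$, respectively $\fp^-$. Here $\fp^+\oplus\fp^-$ is the complexified tangent space of the ball. With any finite Schwartz function, the corresponding theta series is a closed one-form; this construction goes back to Kazhdan, see \cite[Chapter VIII]{BW}. Let $\rH^1[\mu]\subset\rH^1$ be spanned by their classes, for all such $W$. Its complex conjugate is $\rH^1[\mu^\tc]$.

\begin{theorem}[{\cite[Section 4]{Liu}}]\label{thm:albanese}
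The group $\Gal(\Qb/E)$ acts on $\rH^1[\mu]$ by the character $\rho_\mu$.
\end{theorem}

With the opposite convention for the canonical model, $\rho_\mu$ is replaced by $\rho_{\mu^\tc}$ for all $\mu$ at once. Our arguments are symmetric under this change.

\subsection{Cup Products}

\begin{assumption}\label{asp:characters}
In addition to Assumption \ref{asp:main}, suppose:
\begin{enumerate}
\item $E=E_0F$, where $F$ is a totally real quadratic extension of the real subfield $F_0$ of $E_0$;
\item $\Pi=\chi_1\boxplus\dots\boxplus\chi_n$, where the $\chi_j$ are conjugate-symplectic characters whose types are pulled back from $E_0$;
\item $\varepsilon(\frac12,\chi_1)=-1$, and $\varepsilon(\frac12,\chi_j)=1$ for $j\geq2$.
\end{enumerate}
\end{assumption}

Let $e_v$ be the type of $\chi_1$ at a real place $v$. Put $a_v=(m-e_v)/2$ and $b_v=(m+e_v)/2$, and write $(a,b)$ for the pair at $v_\infty$.

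\begin{lemma}\label{lem:sign}
Let $\sigma$ be a cohomological automorphic representation of $H(\dA_F)$ with finite part $\tilde\pi$. Then $\sigma_{v_\infty}$ is the discrete series with lowest $\rU(m)\times\rU(1)$-type
\[
\tau=(1^a,(-1)^b;\,b-a)\subset{\textstyle\bigwedge^a}\fp^+\otimes{\textstyle\bigwedge^b}\fp^- .
\]
\end{lemma}
\begin{proof}
Normalize the local Langlands correspondences by $\psi$ and a trace zero element $\delta\in E_0$, as in \cite{GI}. For a local representation, write $\langle j,\cdot\rangle$ for the value of its character on the generator attached to $\chi_j$. At finite places, \cite[Theorem 4.4]{GI} gives
\[
\langle j,\tilde\pi_v\rangle=\langle j,\pi_v\rangle\,\varepsilon(\tfrac12,\chi_{j,v}).
\]

The real places of $F$ occur in pairs with identical data. So the products over real places of $\langle j,\pi_v\rangle$, of $\varepsilon(\frac12,\chi_{j,v})$, and of $\langle j,\CF_v\rangle$ are all $1$. Here $\CF_v$ is the trivial representation of $\rU(n,0)$. The multiplicity formulae \cite{Mok,KMSW} say that $\prod_v\langle j,\pi_v\rangle=\prod_v\langle j,\sigma_v\rangle=1$. Hence
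\[
\langle j,\sigma_{v_\infty}\rangle=\varepsilon(\tfrac12,\chi_j)\,\langle j,\CF_{v_\infty}\rangle .
\]
In this packet, the character of a discrete series of $\rU(m,1)$ differs from that of $\CF_{v_\infty}$ on exactly one generator. That generator corresponds to the $\rU(1)$-entry of the Harish-Chandra parameter; see \cite{Ich}. So this entry is $e_{v_\infty}/2=(b-a)/2$, and the lowest type is $\tau$.
\end{proof}

\begin{proposition}\label{prop:cup}
Write $\chi_1=\mu_1\cdots\mu_m$, with the $\mu_i$ conjugate-symplectic of weight one. Let $\cC\subset\rH^m$ be spanned by the products $\beta_1\cup\dots\cup\beta_m$ with $\beta_i\in\rH^1[\mu_i]$. Then the $\tilde\pi$-isotypic part of $\rH^m$ lies in $\cC$, and the $\tilde\pi^\vee$-isotypic part lies in $\overline\cC$.
\end{proposition}
\begin{proof}
The second assertion is the complex conjugate of the first. The space $\cC$ is stable under $H(\dA_F^\infty)$, which preserves the $L^2$ product of harmonic forms. So it suffices to take an irreducible space $\sigma$ of automorphic forms as in Lemma \ref{lem:sign}, and to show that its harmonic forms are not all orthogonal to $\cC$.

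\emph{Step 1: a theta lift.}
The partial $L$-function of $\sigma\times\chi_1^{-1}$ is $\zeta_E^S(s)\prod_{j\geq2}L^S(s,\chi_j\chi_1^{-1})$. It has a pole at $s=1$. By \cite[Theorem 3.1]{JW}, as restated in \cite[Section 2]{Wu}, such a pole implies that $\sigma$ has a nonzero global theta lift to $\rU(W)$ for some $W$ of dimension $m$, with splitting character $\chi_1$. Let $B(\phi)\in\sigma$ be the orthogonal projection of the theta series $\vartheta_\phi(\cdot,1)$. Then $B$ is a nonzero continuous $H(\dA_F)$-equivariant map, and it is invariant under $\rU(W)(F)$.

\emph{Step 2: the signatures.}
Write the signature of $W_v$ as $(a_v+t,b_v-t)$. Consider the highest weight of a $\rU(s)$-type of $\cP_v$, and subtract $t$ from each entry. By \eqref{eq:fock}, the result has at most $a_v+t$ positive entries and at most $b_v-t$ negative entries. Apply this to $(0^n)$ at the definite places and to $(1^a,(-1)^b)$ at $v_\infty$. If $t>0$ there are too many negative entries, and if $t<0$ there are too many positive ones. Hence $t=0$.

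Exactly $a_v$ of the $\mu_i$ have type $-1$ at $v$. Choose lines $W_1,\dots,W_m$ with the signatures prescribed by $\mu_1,\dots,\mu_m$, the last one so that the discriminant of the sum is that of $W$. By Landherr's theorem, $W\simeq\bigoplus W_i$. Thus for $\phi=\otimes\phi_i$, the function $\vartheta_\phi(\cdot,1)$ is the product of the theta series of the pairs $(W_i,\mu_i)$.

\emph{Step 3: the archimedean vector.}
Let $\phi_\infty\in\bigotimes_{v\mid\infty}\cP_v$ be $1$ at the definite places, and
\[
\det(z_{ij})_{1\leq i,j\leq a}\cdot\det(z'_{a+i,j})_{1\leq i,j\leq b}
\]
at $v_\infty$. Up to sign, this is the value of the wedge product of the $m$ one-form cocycles on the highest weight vector of $\tau$. A harmonic form of $\sigma$ is supported on $\tau$. By Schur's lemma, it now suffices to show that $B(\phi_\infty\otimes\phi^\infty)\neq0$ for some finite Schwartz function $\phi^\infty$.

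Suppose not. The group $\rU(W)(F)$ is dense in $\rU(W)(F_\infty)$. By invariance and continuity, $B$ vanishes on $x\phi_\infty\otimes\phi^\infty$ for all $\phi^\infty$ and all $x$ in the enveloping algebra of $\rU(W)(F_\infty)$.

Every compact type of $\sigma_{v_\infty}$ has highest weight $\tau$ plus a sum of positive noncompact roots. Its first $m$ entries are therefore nonzero, so its degree in the Fock model is at least $m$. Thus $\tau$ has minimal degree. In the joint harmonics, $\tau$ corresponds to a character of $\rU(a)\times\rU(b)$, and its highest weight vector is the above product of determinants. At definite places, the corresponding statements hold for the polynomial $1$.

By \cite[Section 4]{How}, the full theta lift of $\sigma_\infty$ is generated under the enveloping algebra by the image of these joint harmonics. Hence $B$ vanishes on all Fock vectors. They are dense, so $B=0$, which is a contradiction.
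\end{proof}

\section{Tame Derivatives of Hecke \texorpdfstring{$L$}{L}-functions}\label{sec:hecke}

\subsection{Characters and Their Central Values}

\begin{lemma}\label{lem:twist}
Let $K/K^+$ be a CM extension.
\begin{enumerate}
\item There is a conjugate-symplectic character of $K$ of any given type that agrees, on the local units at finitely many places, with given conjugate-symplectic local characters.
\item Let $\lambda$ be conjugate-symplectic. Let $v_1\nmid2$ be an inert place at which both $\lambda$ and $\lambda^2$ have conductor exponent one. Then there is a quadratic character $\eta$ of $K^+$, with any given components at finitely many places other than $v_1$, such that $L(\frac12,\lambda\eta_K)\neq0$. Here $\eta_K=\eta\circ\mathrm N_{K/K^+}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), multiply any conjugate-symplectic character by $z\mapsto\nu(z/z^\tc)$, where $\nu$ is a character of $\rU(1)(K^+)\backslash\rU(1)(\dA_{K^+})$. The requirements prescribe $\nu$ on a compact group supported at finitely many places. Such a group embeds in the quotient, so $\nu$ exists.

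For (2), the automorphic induction of $\lambda$ is a cuspidal representation of $\mathrm{PGL}_2$. By \cite[Theorem B]{FH}, it suffices to find one $\eta$ with the given components for which $\lambda\eta_K$ has root number $1$. We may suppose that the given set contains the real and dyadic places, and all places other than $v_1$ at which $K$ or $\lambda$ ramifies.

Let $\eta$ correspond to $K^+(\sqrt d)$. By \ref{no:root}, the local root number at $v_1$ is independent of $d$. At an unprescribed place $v\neq v_1$, twisting multiplies the local root number by $\eta_{K/K^+,v}(d)$. By the product formula, the global root number is a fixed sign times $\eta_{K/K^+,v_1}(d)$. Both values occur, by weak approximation.
\end{proof}

\begin{theorem}[Katz]\label{thm:katz}
Let $K$ be a CM field in which $p$ splits completely. Let $\lambda$ be a conjugate-symplectic character of $K$ that is unramified above $p$. There is $\Omega_\lambda\in\dC^\times$ with the following property. Let $\Gamma$ be a finite quotient of $K^\times\backslash\dA_K^\times$ with trivial decomposition groups above $p$. Let $R$ be a nonempty finite set of places prime to $p$, containing those ramified in $\Gamma$. Then the function
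\[
\xi\mapsto\Omega_\lambda^{-1}L^R(\tfrac12,\lambda\xi)
\]
on the characters of $\Gamma$ belongs to $\cO[\Gamma]$.
\end{theorem}

This is the integrality of the measure of \cite{Kat,HT}. For the interpolation formula at arbitrary tame level, including imprimitive characters, see \cite[Section 5]{KS}. One twists the measure by $\lambda|\cdot|^{1/2}$ and pushes it forward to $\Gamma$. Every CM type of $K$ is ordinary at $p$. The periods depend only on the type. The factors above $p$ are nonzero and independent of $\xi$, so we absorb them in $\Omega_\lambda$.

\subsection{Construction of the Representation}
Let $E_0$ be a Galois CM field in which $p$ splits completely, and let $F_0$ be its real subfield. Fix a type $e$ of $E_0$ with $|e|\leq m$.

\begin{lemma}\label{lem:pi}
Let $\chi$ be a conjugate-symplectic character of $E_0$ of type $e$, unramified above $p$, with root number $-1$. Let $q$ be an odd prime, unramified in $E_0$, such that all places of $F_0$ above $q$ are inert. Suppose that $\chi$ has a place $v_1\nmid q$ as in Lemma \ref{lem:twist}(2). Then there are $E/F$ and $\pi$ satisfying Assumption \ref{asp:characters}, with $Q=\{q\}$, such that:
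\begin{enumerate}
\item $p$ splits completely in $E$, and the $\chi_j$ are unramified above $p$;
\item $\chi_1=\chi\circ\mathrm N_{E/E_0}$;
\item $L(\frac12,\chi\eta_{E_0})\neq0$, where $\eta=\eta_{F/F_0}$, and $L(\frac12,\chi_j)\neq0$ for $j\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:twist}(2), choose $\eta$ with $L(\frac12,\chi\eta_{E_0})\neq0$ that is trivial above $p$ and $\infty$, and unramified and nontrivial at each place above $q$. It defines $F$. In $E=E_0F$, the prime $p$ splits completely and $q$ is unramified. Every place of $F$ above $q$ splits in $E$. The character $\chi_1$ has root number $\varepsilon(\frac12,\chi)\varepsilon(\frac12,\chi\eta_{E_0})=-1$.

Choose types $e_2,\dots,e_n$ of $E_0$ such that $e,e_2,\dots,e_n$ take the values $\pm1,\pm3,\dots,\pm m$ at every embedding. Choose an inert place $v_2\nmid2$ of $F$, with large residue field, at which $\chi_1$ is unramified. By Lemma \ref{lem:twist}(1), there are characters $\chi_j$ of $E$ of type $e_j$, for $j\geq2$, such that:
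\begin{itemize}
\item $\chi_j$ is unramified above $p$, and $\chi_j/\chi_1$ is unramified above $q$;
\item at $v_2$, the $\chi_j$ are tamely ramified, and their squares are ramified and distinct.
\end{itemize}
Quadratic twists that are trivial above $p$ and $q$ preserve these properties. So Lemma \ref{lem:twist}(2) allows us to assume (3).

Take $\pi_v$ in the local packets of $\chi_1\boxplus\dots\boxplus\chi_n$ for $G$, holomorphic at real places and spherical almost everywhere. The $n$ characters are distinct at $v_2$. Hence the packet at $v_2$ realizes every character of $(\dZ/2)^n$ that is trivial on the diagonal. We can thus choose $\pi_{v_2}$ so that the multiplicity formula of \cite{Mok} holds. Then $\pi$ is discrete, and it is cuspidal because it is tempered.
\end{proof}

\subsection{Nonvanishing}

\begin{proposition}\label{prop:nonvanishing}
There are infinitely many primes $q$ for which there exist $E/F$ and $\pi$ satisfying Assumption \ref{asp:characters}, with $Q=\{q\}$, such that $\chi_1$ has type $e$, $\chi_1$ is ramified at some place above $q$, and $\AJ_\pi\neq0$.
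\end{proposition}
\begin{proof}
\emph{Step 1: choices independent of $q$.}
By Lemma \ref{lem:twist}, choose a character $\chi_0$ of $E_0$ of type $e$ with $L(\frac12,\chi_0)\neq0$. We take it unramified above $p$, with a place $v_1$ as in part (2) of that lemma.

If $\lambda$ is conjugate-symplectic, then $\rho_\lambda$ has infinite image on $\Gal(\Qb/E_0(\mu_{p^\infty}))$. Otherwise a power of $\rho_\lambda$ would be invariant under $\tc$, which its type forbids. So the elements of this group at which $\rho_\lambda$ is a root of unity form a set of measure zero. There are finitely many types bounded by $m$. Hence there is $g_0\in\Gal(\Qb/E_0(\mu_{p^\infty}))$ such that $\rho_\lambda(g_0)$ has infinite order whenever the type of $\lambda$ is bounded by $m$.

Let $K$ be $E_0$ or a quadratic CM extension of $E_0$. Let $\lambda$ be a conjugate-symplectic character of $K$ whose type is pulled back from $E_0$ and bounded by $m$. Put
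\[
\Upsilon(\lambda)=\prod_{\gamma\in\Gal(\Qb/K)\backslash\Gal(\Qb/\dQ)}\bigl(1-\rho_\lambda(\gamma g_0^2\gamma^{-1})\bigr).
\]
This is defined, because $g_0^2$ fixes every quadratic extension of $E_0$. It is nonzero, because conjugation by $\gamma$ permutes the types. Choose an integer
\begin{equation}\label{eq:h}
h>h_0\coloneqq\val\bigl(\Omega_{\chi_0}^{-1}L(\tfrac12,\chi_0)\Upsilon(\chi_0)\bigr),\qquad h\geq1 .
\end{equation}

\emph{Step 2: the prime $q$.}
Let $S$ be a finite set of primes containing $2$, $p$, and those at which $E_0$ or $\chi_0$ ramifies. Take it so large that $O_{E_0}[1/S]$ is principal, and let $U$ be the unit group of this ring. Let $q\notin S$ be any of the infinitely many primes whose Frobenius in $E_0(\mu_{p^h},U^{1/p^h})$ is a complex conjugation.

Then $q\equiv-1\pmod{p^h}$, the prime $q$ splits completely in $F_0$, and the places above it are inert in $E_0$. Fix a place $\fq\mid q$ of $E_0$. Its Frobenius is the square of a complex conjugation, so all elements of $U$ are $p^h$-th powers modulo $\fq$.

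Put $\Delta'=\dZ/p^h$. It follows that a surjection $O_{E_0,\fq}^\times\to\Delta'$ extends to $E_0^\times\backslash\dA_{E_0}^\times$, so as to be trivial above $S$ and unramified outside $\fq$. Regard the characters $\nu$ of $\Delta'$ as Hecke characters. Since $p\nmid q-1$, the character $\nu\nu^\tc$ is everywhere unramified. It is trivial above $S$, hence trivial. As $\nu$ has odd order, $\nu$ is trivial on $\dA_{F_0}^\times$.

For $\nu\neq1$, the character $\chi_0\nu$ has conductor exponent one at $\fq$. By \ref{no:root}, its local root numbers differ from those of $\chi_0$ exactly at $\fq$. So its root number is $-1$. Apply Lemma \ref{lem:pi} to each $\chi_0\nu$ with $\nu\neq1$, obtaining $E_\nu$ and $\pi_\nu$.

We claim that $\AJ_{\pi_\nu}\neq0$ for some $\nu$. Suppose not. Let $\Sigma$ be the union of $\{p\}$ and the finitely many sets given by Theorem \ref{thm:tame}. Then $q\notin\Sigma$.

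\emph{Step 3: the prime $\ell$.}
Let $\mathbf E$ be the compositum of the Galois closures of the $E_\nu$. It is generated by quadratic extensions of $E_0$. The prime $p$ splits completely in it, and $q$ is unramified. Put
\[
\mathbf E_\infty=\mathbf E(\mu_{p^\infty}),\qquad\mathbf N=\mathbf E_\infty(\Sigma^{1/p^\infty},q^{1/p}).
\]
The group $\Gal(\mathbf E_\infty/\mathbf E)$ acts on the pro-$p$ group $\Gal(\mathbf N/\mathbf E_\infty)$ by the cyclotomic character, which is nontrivial modulo $p$. Hence $\mathbf N\cap\mathbf E^{\mathrm{ab}}=\mathbf E_\infty$. Also $q^{1/p}\notin\mathbf E_\infty(\Sigma^{1/p^\infty})$, by ramification at $q$. So there is an element $g$ that agrees with $g_0^2$ on $\mathbf E^{\mathrm{ab}}$, fixes $\Sigma^{1/p^\infty}$, and moves $q^{1/p}$.

For each $k\geq h$, choose by Chebotarev a prime $\ell$ whose geometric Frobenius is sufficiently close to $g$. Then:
\begin{itemize}
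\item $(k,\ell)$ is $\Sigma$-admissible for every $E_\nu$;
\item $\log_q(q)$ is a unit of $\dZ/p^k$;
\item $\prod_{w\mid\ell}(1-\lambda(\varpi_w)\ell^{-1/2})$ has the same valuation as $\Upsilon(\lambda)$, for $\lambda=\chi_0$ and for each of the characters in Lemma \ref{lem:pi}(3).
\end{itemize}

\emph{Step 4: the derivatives.}
Theorem \ref{thm:katz} gives elements $\theta^0\in\cO[\Delta]$ and $\theta\in\cO[\Delta'\times\Delta]$ with
\[
\theta^0(\xi)=\Omega_{\chi_0}^{-1}L^{(\ell)}(\tfrac12,\chi_0\xi_{E_0}),\qquad
\theta(\nu,\xi)=\Omega_{\chi_0}^{-1}L^{(\fq\ell)}(\tfrac12,\chi_0\nu\xi_{E_0}).
\]
Put $\theta_\nu=\theta(\nu,\cdot)\in\cO[\Delta]$. By orthogonality of characters,
\begin{equation}\label{eq:average}
\sum_\nu\theta_\nu\in p^h\cO[\Delta].
\end{equation}

Let $\nu\neq1$. Then $\theta_\nu(\CF)=0$, as the root number is $-1$. Factoring the $L$-function gives
\[
\Theta_\ell(\pi_\nu)=\Omega_\nu\,\theta_\nu\,\theta'_\nu .
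\]
Here $\Omega_\nu$ is a nonzero constant, and $\theta'_\nu\in\cO[\Delta]$ is the product of the elements of Theorem \ref{thm:katz} for the characters in Lemma \ref{lem:pi}(3). By that lemma and Step 3, $\val\theta'_\nu(\CF)$ is finite and independent of $k$. Theorem \ref{thm:tame} and \eqref{eq:leibniz} show that $\partial\theta_\nu\in\cO/p^k$ is killed by a power of $p$ independent of $k$. For $k$ large, we get $\partial\theta_\nu\equiv0\pmod{p^h}$ for all $\nu\neq1$. By \eqref{eq:average},
\begin{equation}\label{eq:zero}
\partial\theta_1\equiv0\pmod{p^h}.
\end{equation}

On the other hand, $\chi_0(\varpi_\fq)=-1$ and $\fq$ has norm $q^2$. Removing the Euler factor at $\fq$ therefore gives
\[
\theta_1=\bigl(1+q^{-1}[2\log_q(q)]\bigr)\theta^0 .
\]
Since $1+q^{-1}\equiv0\pmod{p^h}$, we obtain
\[
\partial\theta_1\equiv2q^{-1}\log_q(q)\,\theta^0(\CF)\pmod{p^h}.
\]
By Step 3 and \eqref{eq:h}, the right side has valuation $h_0<h$. This contradicts \eqref{eq:zero}.
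\end{proof}

\section{Cycles on CM Abelian Varieties}\label{sec:cycles}

\subsection{Preparation}
Let $A$, $E_0$, $M$ and $p$ be as in Theorem \ref{thm:main}. We make the following choices.
\begin{itemize}
\item Let $(\alpha_i)$ be a basis of $\rH^1(A(\dC),\dC)$ consisting of eigenvectors for a CM algebra of degree $2\dim A$, and stable under complex conjugation. By the main theorem of complex multiplication, each $\alpha_i$ has a weight one type $e_i$ of $E_0$. This means that an open subgroup of the Galois group acts on $\alpha_i$ by $\rho_\mu$, for $\mu$ of type $e_i$. The conjugate $\bar\alpha_i$ has type $-e_i$.
\item Let $\alpha\in M$ be a nonzero rational class. Number the basis so that $\alpha_1\wedge\dots\wedge\alpha_m$ has a nonzero coefficient in $\alpha$. Then so does $\bar\alpha_1\wedge\dots\wedge\bar\alpha_m$.
\item Put $e=e_1+\dots+e_m$. It is a type of $E_0$ with $|e|\leq m$.
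\end{itemize}

\begin{lemma}\label{lem:pullback}
Let $\pi$ satisfy Assumption \ref{asp:characters}, with $\chi_1$ of type $e$. Then $\mathbf V_{\pi,L}$ is a direct sum of Tate twists of $\rho_{\chi_1}$ and $\rho_{\chi_1^\tc}$. It lies in the span of the classes $f^*\alpha$, where $f$ runs over the morphisms $X_{L,\Qb}\to A$.
\end{lemma}
\begin{proof}
Choose $\mu_1,\dots,\mu_{m-1}$ of types $e_1,\dots,e_{m-1}$, and put $\mu_m=\chi_1/(\mu_1\cdots\mu_{m-1})$. The first assertion follows from Proposition \ref{prop:cup} and Theorem \ref{thm:albanese}.

We first prove the second assertion after pulling back to a level $L'\subset L$. Take $L'$ normal in $L$ and so small that the finitely many one-forms needed in Proposition \ref{prop:cup} have level $L'$. Let $\beta_i\in\rH^1[\mu_i]$ have level $L'$. Consider the linear map $\rH^1(A)\to\rH^1(X_{L'})$ that sends $\alpha_i$ to $\beta_i$ for $i\leq m$, and the other basis vectors to zero. It commutes with an open subgroup of the Galois group. By Faltings's isogeny theorem, it comes from an element of $\Hom(\mathrm{Alb}\,X_{L',\Qb},A)\otimes\Qb_p$.

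Its $m$-th exterior power sends $\alpha$ to a nonzero multiple of $\beta_1\cup\dots\cup\beta_m$. The map $f\mapsto f^*\alpha$ is polynomial, and the lattice of homomorphisms is Zariski dense in its $\Qb_p$-span. So this product lies in the span of the $f^*\alpha$ for morphisms $f\colon X_{L',\Qb}\to A$. The same argument with the $\bar\alpha_i$ treats the conjugate products.

The reader should interpret the second assertion in this way throughout: the morphisms are taken at a sufficiently small level, and $\mathbf V_{\pi,L}$ is identified with its pullback.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $N=M_p^\vee(1-r)\otimes\Qb_p$, and suppose that the image of $\AJ_M$ spans a finite-dimensional space. Choose a number field $K_0$ over which $A$ is defined, with the following two properties. The representation $N$ of $\Gal(\Qb/K_0)$ is a sum of characters. Moreover, the image of $\AJ_M$ in $\varinjlim_K\rH^1(K,N)$ is fixed pointwise by $\Gal(\Qb/K_0)$.

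Apply Proposition \ref{prop:nonvanishing} with a prime $q$ that is unramified in $K_0$ and above which $A$ has good reduction. We obtain a homologically trivial $\Qb_p$-cycle $Z$ on some $X_L$ with $\AJ_\pi(Z)\neq0$. Apply the Hecke projector for $\tilde\pi$ or for $\tilde\pi^\vee$. We may then assume that the whole Abel--Jacobi image of $Z$ is a nonzero class
\[
\kappa\in\rH^1(E,\mathbf V'),
\]
where $\mathbf V'$ is one of the two isotypic summands of $\mathbf V_{\pi,L}$. By Proposition \ref{prop:cup} and Theorem \ref{thm:albanese}, the Galois group acts on $\mathbf V'$ by a single character $\rho$. It is a Tate twist of $\rho_{\chi_1}$ or $\rho_{\chi_1^\tc}$, so it is ramified at a place above $q$.

Pull $Z$ back to the level $L'$ in the proof of Lemma \ref{lem:pullback}. The Poincar\'e pairing is perfect on $\mathbf V_{\pi,L}$. So pairing with the classes $f^*\alpha$, for $f\colon X_{L',\Qb}\to A$, gives linear forms that span the dual of $\mathbf V'$. Restriction to a finite extension is injective on $\rH^1$ with rational coefficients. Hence there is an $f$ with
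\[
\AJ_M(f_*Z)=f_*\kappa\neq0\quad\text{in }\varinjlim_K\rH^1(K,N).
\]

Project to a line of $N$, with character $\rho'$, on which this class remains nonzero. The result is the image of $\kappa$ under a linear map $\mathbf V'\to\rho'$. Since $\kappa$ is defined over $E$, the group $\Gal(\Qb/EK_0)$ acts on the result by $\rho'/\rho$. By the choice of $K_0$, this character is trivial. But $EK_0$ and $\rho'$ are unramified above $q$, whereas $\rho$ is not. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:griffiths}]
Choose a simple sub-Hodge structure $M'\subset\rH^{2i+1}(Y(\dC),\dQ)$ of level $2j+1$. By hypothesis, there is a correspondence $\Gamma$ from a CM abelian variety $A$ to $Y$ such that $\Gamma^*$ is nonzero on $M'$. Up to a Tate twist, it maps $M'$ isomorphically onto some $M\subset\rH^{2r-1}(A(\dC),\dQ)$. We have $r\geq2$, because $j\geq1$. By functoriality and Theorem \ref{thm:main}, the image of $\AJ_{M'}$ spans an infinite-dimensional space, for a suitable $p$.

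It remains to see that $\AJ_{M'}$ vanishes on $N_j$. A homologically trivial cycle of dimension $i'<j$ on $Y'$ has its Abel--Jacobi image in the Galois cohomology of $\rH_{2i'+1}(Y')$. This Hodge structure has level less than $2j+1$. So every correspondence induces the zero map from it to the appropriate Tate twist of the simple Hodge structure $M'^\vee$.
\end{proof}

\end{document}
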